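# Multilevel Algorithms for Matrix Product States of Gapless Bose Gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Multigrid schemes improve the optimization of matrix product states (MPS) for continuum models, but come with no guarantee of convergence. Here we present a multilevel algorithm for one-dimensional bosons with contact repulsion in an optical lattice, and prove that it converges without assuming a spectral gap. For every interaction strength, every lattice depth and almost every chemical potential, it finds the ground state of $L$ unit cells to accuracy $\epsilon$. The bond dimension is $\exp[O(\log^4(L/\epsilon))]$ on every grid. The cost is linear in the number of grid points and quasi-polynomial in $L/\epsilon$. The proof bounds the entanglement in terms of the thermodynamic compressibility.

---

A variational calculation succeeds only if the ansatz contains a good approximation of the ground state and the optimization finds it. For MPS and the density matrix renormalization group (DMRG) [1], the second requirement becomes delicate on fine grids. Dolfi, Bauer, Troyer and Ristivojevic [2] showed numerically that a multigrid scheme removes the stagnation of DMRG for bosons in an optical lattice. Their benchmark lies in the insulating phase, and their scheme asks that all levels stay in one phase. Refinement has since been developed for continuous MPS [3], finite elements [4] and wavelets [5], again on numerical evidence.

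Guarantees are known for gapped chains, which obey an area law [6,7] and, for finite local dimension, can be solved in polynomial time [8]. The rigorous renormalization group [9] also treats chains with polynomially many states in a fixed energy window, but a Luttinger liquid is expected to have $e^{c\sqrt L}$ of them. The standard MPS bound for critical chains takes the scaling of Rényi entropies as an input [10]. Entanglement bounds for non-negative wave functions assume decorrelation [11], and algorithms based on Lee–Yang theory use a field to open a gap [12]. We know of no earlier proof that the gapless ground state of the interacting gas in an optical lattice has an MPS approximation of quasi-polynomial size.

In this Letter we prove that such an approximation exists and give a deterministic algorithm that finds it. The results hold in the superfluid as well as the insulator, and include the homogeneous gas.

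We start with the model of Ref. [2], with no cutoff on the occupations. In units where $\hbar^2/2m$ and the lattice period are one, an open chain of $L\ge2$ cells with $N=2^j$ sites per cell has

$$H=-t\sum_{\langle xy\rangle}(c_x^\dagger c_y+\text{h.c.})+\sum_x\Big[(2t+V_x-\mu)\hat n_x+\frac U2\hat n_x(\hat n_x-1)\Big].\tag{1}$$

Here $t=N^2$, $U=gN$ with $g>0$, and $V_x=V((x+\frac12)/N)$ for a Lipschitz potential $V$ of period one. Ground states minimize $H$ in Fock space. We take them to have definite particle number and non-negative amplitudes. Constants $C$ depend only on $g$, $V$ and a bound $\mu_0$ on $|\mu|$.

The pressure $p(\mu)$ is the limit of minus the ground state energy per cell on rings of $2^i$ cells, whose existence is shown below. We measure the compressibility by

$$\kappa=\sup_{0<\eta\le1}\frac{p(\mu+\eta)+p(\mu-\eta)-2p(\mu)}{\eta^2},\qquad \nu=\sqrt{1+\kappa}.\tag{2}$$

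The algorithm works on the grid $\min(N,N_*)$, where $N_*$ is polynomial in $L/\epsilon$. Ground states will be shown to have at most $C_0L$ particles, with $C_0$ a constant integer, so we restrict each site to $n_{\max}=2C_0L$ particles at no error. A single cell is diagonalized exactly, at polynomial cost. Longer chains are solved recursively.

The *merging* operation takes the solutions for $\lfloor L/2\rfloor$ and $\lceil L/2\rceil$ cells, forms their product, and applies

$$O=\Big[1+\sum_x(c_x+c_x^\dagger)\Big]^k,\qquad \|O\|\le\Gamma=(1+2NL\sqrt{n_{\max}})^k.\tag{3}$$

This is a matrix product operator of bond dimension $k+1$. It lets the state adjust its large-scale density in one step.

*Filtering* repeatedly multiplies the normalized state by $2b_H-H$, where $b_H\ge\|H\|$ is polynomial in $NL$. After each multiplication we normalize, sweep once from left to right discarding all Schmidt coefficients below a threshold $\theta$, and normalize again. The final result is compressed by singular value decompositions.

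*Prolongation* takes the result to a grid $r$ times finer by replacing $c_x^\dagger$ with $r^{-1/2}\sum_y c_y^\dagger$, summed over the subsites of $x$. This isometry is the prolongation of Ref. [2] with multinomial weights. It multiplies the bond dimension $M$ by at most $n_{\max}+1$, and its cost is linear in $N$.

Our results are the following. Errors are in vector norm, with $0<\epsilon\le\frac12$. Costs count arithmetic operations, with matrix decompositions charged polynomially in their dimension. The parameters of the algorithm are fixed in the proofs.

**Theorem 1.** *If $\kappa<\infty$, every ground state of (1) is within $\epsilon$ of an MPS with*

$$\log M\le C\nu\,\log L\,\log^2(NL/\epsilon).\tag{4}$$

*If the chain and its repeated halves have unique ground states with gaps at least $\Delta\in(0,1]$, then merging and filtering on the grid $N$ find such an MPS in $\exp[C\nu^3\log^7(NL/(\epsilon\Delta))]$ operations.*

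**Theorem 2.** *For almost every $\mu$ there is a constant $C_\mu$ such that the following holds for all $L$, $N$ and $\epsilon$. The ground state is unique, and the algorithm returns an MPS within $\epsilon$ of it, with*

$$M\le e^{C_\mu\log^4(L/\epsilon)},\qquad \text{cost}\le N\,e^{C_\mu\log^{10}(L/\epsilon)}.\tag{5}$$

To prove them we represent two copies of the gas by oriented lines in space and imaginary time. We show that few lines cross any large box, and that this bounds both the entanglement and the loss of overlap in a merge. We will need *networks* $G$, which are disjoint unions of chains and rings made of $|G|$ whole cells. Their Hamiltonian is (1), and their lowest energy is $E(G)$.

The first step is a bound on the *local density*. For any set $I$ of $|I|$ cells, with particle number $\hat n_I$,

$$H-w\hat n_I\ge E(G)-Cw|I|\quad(0\le w\le3),\qquad\langle e^{2\hat n_I}\rangle\le e^{C|I|},\tag{6}$$

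where the average is in a ground state. In particular, ground states have at most $C_0|G|$ particles.

To see this, let $H_c$ be the interaction energy of a cell $c$ plus the terms $t(c_x-c_y)^\dagger(c_x-c_y)$ of its inner bonds. For every power of two $m$,

$$H_c\ge c_0m(\hat n_c-m),\qquad c_0=\min(\tfrac12,\tfrac g4).\tag{7}$$

For $m>N$ the interaction alone gives (7). For $m\le N$ we cut the cell into $m$ blocks. A function $u$ on a block obeys $\|u\|^2\le2(N/m)|u(y)|^2+2m^{-2}t\sum|\nabla u|^2$ for every site $y$. Hence the kinetic energy of one particle plus half its interaction with another is at least $c_0m$. Pairing the particles cyclically in each block that holds two or more gives (7).

Now let $\phi$ be a ground state of $H'=H-w\hat n_I$, with energy $E'$. Let $\bar n$ be its largest mean cell occupation, attained at $c$, and put $\chi_x=\max(0,1-\mathrm{dist}(x,c)/N)$. We multiply

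$$0\le\langle c_x\phi|H'-E'|c_x\phi\rangle=\langle c_x^\dagger[H',c_x]\rangle$$

by $\chi_x^2$ and sum over $x$. Moving $\chi$ inside the kinetic form costs $t(\chi_x-\chi_y)^2|\langle c_x^\dagger c_y\rangle|\le\frac12\langle\hat n_x+\hat n_y\rangle$ per bond, so $\langle H_c\rangle\le C\bar n$. By (7) with a large fixed $m$, $\bar n\le C$. Since $E(G)\le E'+w\bar n|I|$, the first part of (6) follows.

For the second part, define $\chi$ using the distance to $I$, and let $I^+$ be $I$ with its neighboring cells. Put $F=\exp(s\sum\chi_x\hat n_x)$ for $0\le s\le1$. The Hermitian part of $FHF^{-1}$ is at least $H-2\hat n_{I^+}$, and $F\psi$ is an eigenvector of $FHF^{-1}$ with eigenvalue $E(G)$. The first part with $w=3$ therefore gives $\langle\hat n_{I^+}\rangle\le C|I|$ in the normalized state $F\psi$. Integrating $\partial_s\log\|F\psi\|^2\le C|I|$ completes the proof of (6).

We next introduce the *lines*. They combine the use of duplicate systems [13] with loop representations [14] and switching arguments [15]. For $n$ labeled particles, $e^{-TH}$ is an integral over world lines $\omega$. The weight $w(\omega)$ has a factor $t$ per hop, times the exponential of minus the time-integrated diagonal energy. For a functional $\Phi\ge0$ that does not depend on labels, define an operator on symmetric wave functions by

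$$\langle u|\mathcal K_T[\Phi]|v\rangle=\int d\omega\,w(\omega)\,\Phi(\omega)\,u(\omega_T)\,v(\omega_0).$$

Its norm is attained on $u,v\ge0$. The Cauchy–Schwarz inequality thus gives

$$\|\mathcal K_T[\Phi\Phi']\|^2\le\|\mathcal K_T[\Phi^2]\|\,\|\mathcal K_T[\Phi'^2]\|.\tag{8}$$

Taking $u=v$ to be a ground state and multiplying by $e^{TE(G)}$ defines a stationary probability measure on paths.

We *fold* two disjoint segments $I,I'$ with identical potentials by pairing their corresponding sites. Particles in $I$ are red and those in $I'$ are blue. On each pair of particles that occupy partner sites we place Poisson marks at rate $U$. At each mark we exchange the two labels with probability $\frac12$. This decoration changes no label-independent quantity.

The decorated weight has a factor $U/2$ per mark. Its diagonal energy contains $U$ for every pair at the same folded position, *whatever their colors*. Colors enter only through two constraints: they are constant between marks, and the two particles at a mark have opposite colors both before and after it.

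Cut the world lines in $I\cup I'$ at the marks. At each mark, join the two earlier pieces to each other, and likewise the two later pieces. The resulting curves are the lines. They are closed, or they end at the *bottom* (time 0), at the *top* (time $T$), or at an *exit*, which is a hop into or out of a segment. Directing red pieces forward and blue pieces backward in time orients each line.

*Reversing* a line exchanges the colors along it and preserves the weight. If the line has an exit, the reversed hop needs a bond to the partner site. Disjoint folds can be used together. Since the marks are independent given the paths, the lines in a smaller space-time box have the same law as if only that box were folded.

From now on $\lambda\ge2\log(N|G|)$, $\zeta=e^{-\lambda}$ and $n\le C_0|G|$. A *weak bond* has hopping $\zeta t$. Adding one changes $H$ by at most $C/|G|$ in norm.

*Horizontal crossings* are controlled by an imaginary gauge field, as in Ref. [16]. Let $I,I'$ be non-adjacent folded segments of $\ell\ge12\lambda$ cells, with outer neighbors at both ends. Let $k_h$ count the lines that join a left exit to a right exit. Then

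$$\|\mathcal K_T[e^{\lambda k_h}]\|\le e^{-TE(G)+CT\lambda^2/\ell}.\tag{9}$$

Write $k_h=k_++k_-$ according to orientation. By convexity it suffices to bound $\mathcal K_T[e^{2\lambda k_\pm}]$, and we treat the lines directed to the right. Let $J$ be the net number of rightward hops on the inner bonds of $I$, divided by $N$. Put $\alpha=12\lambda/\ell\le1$. By (8),

$$\|\mathcal K_T[e^{2\lambda k_+}]\|^2\le\|\mathcal K_T[e^{\alpha J}]\|\,\|\mathcal K_T[e^{4\lambda k_+-\alpha J}]\|.$$

In the last factor we reverse all $k_+$ lines, using four added weak bonds for their exits. This map is injective, because the weak hops identify the reversed lines. It multiplies the weight by $\zeta^{2k_+}$.

Each such line crosses every inner bond once on balance, so its net red current exceeds its net blue current by one. Reversing it therefore lowers $J$ by $\ell-1/N\ge\ell/2$. Since $4\lambda+2\lambda-\alpha\ell/2=0$, the last factor is at most the norm of $\mathcal K_T[e^{-\alpha J}]$ with weak bonds. The tilts $e^{\pm\alpha J}$ give generators whose Hermitian parts are at least $H-2\alpha^2\hat n_I-C/|G|$. Now (6) gives (9).

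*Rewiring* changes the network at little cost. Let $x,x'$ be the right ends of $I,I'$, with outer neighbors $y,y'$. The network $G^\times$ has the bonds $x'y$ and $xy'$ in place of $xy$ and $x'y'$. Let $\mathcal K^\times$ refer to $G^\times$ with the two old bonds kept as weak bonds. If $\Phi$ depends only on paths and marks outside $I\cup I'$, then

$$\|\mathcal K_T[\Phi]\|^2\le(N|G|)^n\,e^{-TE(G)+CT\lambda^2/\ell}\,\|\mathcal K^\times_T[\Phi^2]\|.\tag{10}$$

Indeed, by (8) and (9) it remains to bound $\mathcal K_T[\zeta^{k_h}\Phi^2]$. We reverse every line that has a right exit but no left exit. These lines now use the new bonds, and the old bonds are used exactly $k_h$ times. The map is injective and preserves $\Phi$. It may change the boundary values of $u$ and $v$, which we bound by the constant function 1, of squared norm $(N|G|)^n$. This proves (10).

Take $\Phi=1$, let $n$ be the particle number of a ground state, and let $T\to\infty$. Since rewiring twice restores $G$, we obtain

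$$|E(G^\times)-E(G)|\le C\lambda^2/\ell.\tag{11}$$

Two rings $R_m$ of $m$ cells rewire into $R_{2m}$, with $\ell=m/2$. We apply (11) to the lengths $2^im$, with $\lambda+2i$ in place of $\lambda$, and sum over $i\ge0$. This shows that $p$ exists and that

$$|E(R_m)+mp(\mu)|\le C\lambda^2/m\tag{12}$$

whenever $m\ge24\lambda$ is a power of two and $\lambda\ge2\log(2Nm)$.

*Vertical crossings* are controlled by the compressibility. Let $A$ be the chain of $L$ cells and $b$ one of its bonds. Let $B$ be either a copy of $A$ or, if $b$ separates two cells, a copy with $b$ removed. We take $G=A\sqcup B$.

Let $\ell\ge12\lambda$ be a power of two. Let $S\subset A$ be a segment of $3\ell$ cells, at least $2\ell$ cells away from $b$ and from the ends of the chain. Fold it with its copy $S'\subset B$, and let $k_v$ count the lines that join bottom to top. For $T=\nu\ell$ we claim

$$\|\mathcal K_T[e^{\lambda k_v}]\|\le e^{-TE(G)+C\nu\lambda^2}.\tag{13}$$

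The two segments of $\ell$ cells that flank $S$ have identical potentials, by periodicity. Rewiring them pinches off a ring $R$ of $4\ell$ cells containing $S$. The operator in (13) is symmetric by time reversal, so the norm of its $m$th power is the $m$th power of its norm. We apply (10) to $m$ successive time slabs and let $m\to\infty$:

$$\|\mathcal K_T[e^{\lambda k_v}]\|^2\le e^{-TE(G)+C\nu\lambda^2}\,\|\mathcal K_T^\times[e^{2\lambda k_v}]\|.\tag{14}$$

Write $k_v=k_\uparrow+k_\downarrow$. By convexity it suffices to bound $\mathcal K^\times_T[e^{4\lambda k_\uparrow}]$, the other orientation being analogous. Put $Y=\int_0^Tn_R\,ds$ and $\eta=10\lambda/T\le1$. By (8),

$$\|\mathcal K^\times_T[e^{4\lambda k_\uparrow}]\|^2\le\|\mathcal K^\times_T[e^{\eta Y}]\|\,\|\mathcal K^\times_T[e^{8\lambda k_\uparrow-\eta Y}]\|.$$

At almost every time, an upward line has one more red strand than blue strands. Reversing all upward crossings therefore lowers $Y$ by $Tk_\uparrow$. It turns the last functional into $\zeta^{2k_\uparrow}e^{-\eta Y}$, and recolors $k_\uparrow$ particles at the bottom and $k_\uparrow$ at the top. Given these two sets of particles, the map is injective.

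Let $\tau_i$ move particle $i$ to its partner site, with $\tau_i=0$ on unfolded sites. Summing over the two sets applies $Z=\prod_i(1+\zeta\tau_i)$ to both boundary vectors, and $\|Z\|\le e^{\zeta n}\le C$. So the last norm is at most $C\|\mathcal K_T^\times[e^{-\eta Y}]\|$.

The tilts $e^{\pm\eta Y}$ shift the chemical potential on $R$ by $\pm\eta$. By (2) and (12),

$$E(R;\mu+\eta)+E(R;\mu-\eta)\ge2E(R;\mu)-4\ell\kappa\eta^2-C\lambda^2/\ell.$$

Since $T\ell\kappa\eta^2\le100\nu\lambda^2$, this gives $\|\mathcal K^\times_T[e^{2\lambda k_v}]\|\le e^{-TE(G^\times)+C\nu\lambda^2}$. Together with (11) and (14) it proves (13).

We now fold all of $A$ with $B$, separately on each side of $b$, so that hops across $b$ are exits. We use the stationary measure of $\psi_A\otimes\psi_B$ for a time $\nu L$. Let $K$ count the *through lines*, which have exactly one end at the top. Then

$$\Pr(K>k)\le e^{-\lambda}\quad\text{for}\quad k\ge C\nu\lambda\log L.\tag{15}$$

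To prove this, let $\ell_0$ be the power of two in $[12\lambda,24\lambda)$. There are $O(\lambda)$ cells closer than $8\ell_0$ to $b$ or to an end of the chain. By (6), they hold at most $C\lambda$ particles at the top, except with probability $e^{-\lambda}/2$.

For any other cell, let $d$ be its distance to the nearest of these three points. Choose the power of two with $4\ell\le d<8\ell$, and cover the cell by the aligned block of $\ell$ cells that contains it. Only $O(1)$ blocks of each size occur, so there are $O(\log L)$ in total.

Let $S$ be such a block together with its two neighboring blocks. A through line whose top end lies in the middle block must leave the box formed by $S\cup S'$ and the last $\nu\ell$ units of time. It thus crosses the box vertically, or crosses a neighboring block horizontally. By (9) and (13), each of these three counts obeys $\langle e^{\lambda\cdot\text{count}}\rangle\le e^{C\nu\lambda^2}$. Markov's inequality and a union bound give (15).

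Few through lines make the two copies almost interchangeable. Let the *history* $h$ consist of the initial occupations of $A$, and the times and directions of its hops across $b$. Let $W_h(\sigma)\ge0$ be the amplitude for the occupations $\sigma=(\sigma_<,\sigma_>)$ at the top, given $h$. It includes the initial amplitude $\psi_A$ and the factor $e^{\nu LE(A)}$.

Given $h$, the two sides evolve independently, so $W_h$ is a product vector across $b$. Moreover $\int W_h\,dh=\psi_A$, and the joint density of $(h,\sigma)$ is $W_h(\sigma)\psi_A(\sigma)$. Primes will denote the same objects for $B$. With $q=\Pr(K\le k\,|\,h,\sigma,h',\sigma')$ we have the *exchange inequality*

$$q\,W_h(\sigma)\,W'_{h'}(\sigma')\le(OW'_{h'})(\sigma)\,(OW_h)(\sigma').\tag{16}$$

To derive it, reverse all lines that have both ends at the top. This involution preserves the weight and both histories. It recolors all but $K$ particles at the top. The left side of (16) is therefore at most $\sum_{i\le k}(\sum_a\tau_a)^i(W_h\otimes W'_{h'})$, evaluated at $(\sigma',\sigma)$.

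On symmetric functions, $\sum_a\tau_a=\sum_x(c_x^\dagger\otimes c_x+c_x\otimes c_x^\dagger)$. The sum over $i$ is thus bounded entry by entry by $O\otimes O$. The cutoff $n_{\max}$ plays no role, because the total particle number is conserved and at most $n_{\max}$. This proves (16).

Multiplying (16) by $\psi_A(\sigma)\psi_B(\sigma')$, summing, and integrating over histories gives $\langle\psi_A|O|\psi_B\rangle^2\ge\Pr(K\le k)$. Hence

$$\langle\psi_A|O|\psi_B\rangle\ge\tfrac12.\tag{17}$$

For a copy $B$ of $A$, with $\psi_B=\psi_A=\psi$, we can instead reverse only those top-to-top lines that lie to the right of $b$. With $q'=\Pr(K\le k\,|\,\sigma,\sigma')$, the same argument gives

$$q'\,\psi(\sigma)\,\psi(\sigma')\le(O\psi)(\sigma_<,\sigma'_>)\,(O\psi)(\sigma'_<,\sigma_>).\tag{18}$$

These inequalities bound the *entanglement*. We show that for every bond $b$ and every $\lambda\ge2\log(2NL)$ there is a vector $\tilde\psi$ with

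$$\|\psi-\tilde\psi\|\le4e^{-\lambda/2},\qquad\|\tilde\psi\|_1\le\Lambda=e^{C\nu\lambda^2\log L},\tag{19}$$

where $\|\cdot\|_1$ is the sum of the Schmidt coefficients at $b$. The history plays the role of Wyner's common variable [17].

Take the smallest $k$ allowed in (15), so that $\log\Gamma\le C\nu\lambda^2\log L$. Let $f(h)=\langle\psi|W_h\rangle$ be the marginal density of $h$. Then (16) reads

$$\frac{W_h(\sigma)}{f(h)\psi(\sigma)}\le\frac1q\cdot\frac{(OW_{h'})(\sigma)}{f(h')\psi(\sigma)}\cdot\frac{(OW_h)(\sigma')}{f(h)\psi(\sigma')}\cdot\frac{f(h')\psi(\sigma')}{W_{h'}(\sigma')}.$$

The two copies are independent, so each of the two middle ratios has mean at most $\langle\psi|O|\psi\rangle\le\Gamma$. The last ratio has mean at most 1. By (15), $q\ge\frac12$ except with probability $2\zeta$. Markov's inequality then bounds the left side by $2\Gamma^2\zeta^{-3}$, except with probability $5\zeta$.

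Let $F_<^2$ and $F_>^2$ be the marginals of $\psi^2$ on the two sides, and let $F=F_<\otimes F_>$, a unit vector. Then (18) reads

$$\frac{\psi(\sigma)}{F(\sigma)}\le\frac1{q'}\cdot\frac{(O\psi)(\sigma_<,\sigma_>')}{F(\sigma_<,\sigma_>')}\cdot\frac{(O\psi)(\sigma'_<,\sigma_>)}{F(\sigma'_<,\sigma_>)}\cdot\frac{F(\sigma')}{\psi(\sigma')}.$$

The three ratios again have means at most $\Gamma$, $\Gamma$ and 1, so the same bound holds. With $\Lambda=4\Gamma^4\zeta^{-6}$ we conclude that

$$r_h(\sigma):=\frac{W_h(\sigma)}{\Lambda f(h)F(\sigma)}\le1\quad\text{except with probability }10\zeta.$$

Define $\tilde W_h=\Lambda f(h)F\min(r_h,1/r_h)$ on the support of $W_h$, and zero elsewhere. That support is a product set, and $r_h$ factorizes on it. The identity

$$\min(r,1/r)=\int_{-\infty}^{\infty}\frac{r^{is}\,ds}{\pi(1+s^2)}$$

thus writes $\tilde W_h$ as an average of product vectors of norm at most $\Lambda f(h)$. So $\tilde\psi=\int\tilde W_h\,dh$ has $\|\tilde\psi\|_1\le\Lambda$. Moreover $0\le\tilde W_h\le W_h$, and $\tilde W_h=W_h$ where $r_h\le1$. Therefore

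$$\|\psi-\tilde\psi\|^2\le\langle\psi|\psi-\tilde\psi\rangle\le\Pr(r_h>1)\le10\zeta,$$

which proves (19).

Keeping $M$ Schmidt coefficients of $\tilde\psi$ adds an error of at most $\Lambda/\sqrt M$. If a vector is within $\epsilon_b$ of Schmidt rank $M$ at each bond $b$, a sweep of singular value decompositions gives an MPS of bond dimension $M$ within $(\sum_b\epsilon_b^2)^{1/2}$ [10,18]. We choose $\lambda=C\log(NL/\epsilon)$ and $M=\lceil64NL\Lambda^2/\epsilon^2\rceil$, so that $\epsilon_b\le\epsilon/(4\sqrt{NL})$. This proves (4).

We turn to the *convergence* of the algorithm, which borrows merging along a tree and the idea of trimming from Refs. [8,9]. Fix $k$ by (15) with $\lambda=2\log(2NL)$. On every level we aim for the accuracy

$$\epsilon'=\min\Big(\frac1{8\Gamma},\frac{\epsilon}{16\sqrt{NL}}\Big).$$

Suppose that both halves have been solved to this accuracy. By (17), the normalized merged state has overlap at least $a_0=1/(4\Gamma)$ with the ground state $\psi$.

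Put $\gamma=\Delta/(3b_H)$. Multiplication by $2b_H-H$ reduces the excited component, relative to the ground state component, by a factor of at most $1-\gamma$. It thus takes an overlap $a$ to at least $a+\gamma a(1-a^2)/2$.

A truncation at one bond removes a vector $d$ with $\|d\|\le1$ whose Schmidt coefficients are below $\theta$. It does not increase the norm, or the ranks at earlier bonds. Applying (19) with a second parameter $\lambda'$, and the corresponding $\Lambda'$, gives

$$|\langle\psi|d\rangle|\le\theta\Lambda'+4e^{-\lambda'/2}.$$

We choose $\lambda'$, and then $\theta$, so that $NL$ times this bound is at most $a_0\gamma\epsilon'^2/8$. While $1-a^2\ge\epsilon'^2/2$, each filtering step then raises $a$ by at least $\gamma a(1-a^2)/4$. After $O(\gamma^{-1}\log(1/(a_0\epsilon')))$ steps the error is at most $\epsilon'$. It stays so, because the lower bound on the new overlap increases with $a$. This closes the induction over levels, and the final compression yields (4).

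After every sweep the bond dimension is at most $\theta^{-2}$, so the cost is polynomial in $NL$, $k$, $1/\gamma$ and $1/\theta$. With $\mathcal L=\log(NL/(\epsilon\Delta))$ we have $\log\Gamma=O(\nu\mathcal L^3)$ and $\lambda'=O(\nu\mathcal L^3)$. Hence $\log(1/\theta)=O(\nu^3\mathcal L^7)$, which completes the proof of Theorem 1.

For Theorem 2 we first control the *finite-size gap*. The function $\mu\mapsto E(A)$ is concave and piecewise linear with integer slopes. It has at most $C_0L$ kinks in the range considered. Suppose that $\mu$ is at distance at least $\delta'\le1$ from every kink. Then the ground state has a unique particle number $n$, and every other sector lies at least $\delta'$ higher.

Let $\phi$ be a real excited eigenvector in the sector $n$, with energy $E+\Delta'$. We fold the whole chain with a copy and put $\Xi=\psi\otimes\phi-\phi\otimes\psi$, so that

$$\langle\Xi|e^{-TH}|\Xi\rangle=2e^{-T(2E+\Delta')}.$$

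Configurations without a vertical crossing cancel in pairs, since reversing all lines that end at the top changes the sign of $\Xi$ there. In any other configuration we reverse the vertical crossing with the lowest label at the bottom. This maps injectively into the sectors $(n\pm1,n\mp1)$. Their total weight is at most a $T$-independent multiple of $e^{-T(2E+2\delta')}$. Letting $T\to\infty$ gives $\Delta'\ge2\delta'$, so the gap is at least $\delta'$.

The pressure is convex, with slope $\rho\in[0,C_0]$. Hence $\kappa\le\sup_{\eta\le1}\eta^{-1}d\rho([\mu-\eta,\mu+\eta])$. By the Hardy–Littlewood maximal inequality, the set of $|\mu|\le\mu_0$ with $\kappa>s$ has length at most $C/s$.

Fix $0<\delta\le1$. Summing the exceptional lengths over $L$ and $j$, we find that outside a set of length $C\delta$,

$$\kappa\le\frac{(1+j)^2}{\delta},\qquad\text{gap}\ge\Delta_N:=\frac{\delta}{L^3(1+j)^2}\quad\text{for all }L\ge1,\ N=2^j.\tag{20}$$

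Almost every $\mu$ satisfies (20) for some $\delta>0$.

It remains to bound the error of prolongation. For such $\mu$, let $\psi_N$ be the ground state on the grid $N$ and $\Pi$ the prolongation with $r=2$. We show that

$$\|\Pi\psi_N-\psi_{2N}\|\le CL^{3/2}N^{-1/8}\Delta_{2N}^{-1/2}.\tag{21}$$

Let $P$ be the one-particle prolongation and $m=NL$. Let $D,D'$ be the coarse and fine one-particle kinetic energies. Their eigenvectors $e_i,e_i'$ are sine waves, with eigenvalues

$$\varepsilon_i=4N^2\sin^2\frac{\pi i}{2m+2},\qquad\varepsilon_i'=16N^2\sin^2\frac{\pi i}{4m+2}.$$

Both are at least $i^2/L^2$. For $i\le m$ we have $\|Pe_i-e_i'\|\le Ci/m$ and $1\le\varepsilon_i'/\varepsilon_i\le1+Ci/m$.

Define $Qe_i=(\varepsilon_i/\varepsilon_i')^{1/2}e_i'$. Define $Q'e_i'=e_i$ for $i\le m$, and $Q'e'_i=0$ otherwise. Both maps are contractions that do not raise the kinetic energy. Summing over modes with the Cauchy–Schwarz inequality gives

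$$\|(Q-P)u\|^2\le\frac{CL}N\langle u|D|u\rangle,\qquad\|(PQ'-1)u\|^2\le\frac{CL}N\langle u|D'|u\rangle.$$

Ground states have $n\le C_0L$, and kinetic energy at most $C$ per particle because $E\le0$. Replacing one particle at a time therefore gives

$$\|Q^{\otimes n}\psi_N-\Pi\psi_N\|\le\xi:=CL^{3/2}N^{-1/2}.$$

We may assume $\xi\le\frac12$, since (21) is trivial otherwise.

The map $\Pi$ preserves the interaction energy, doubles the kinetic energy, and changes the potential energy by $O(n/N)$. On the fine grid, the contact energy of one pair in a vector $v$ is at most $2g\|v\|\,\|D_1'^{1/2}v\|$, where $D'_1$ acts on one of the two particles. This follows from $\max|u|^2\le2\|u\|\|\nabla u\|$. Applied to $Q^{\otimes n}\psi_N-\Pi\psi_N$, it shows that the interaction energies of the two vectors differ by at most $Cn^2\sqrt\xi$.

The normalized trial state $Q^{\otimes n}\psi_N$ thus has energy at most $E_N+CL^3N^{-1/4}$, where $E_N$ is the ground state energy on the grid $N$. The same argument with $Q'$ gives $E_N\le E_{2N}+CL^3N^{-1/4}$. So the trial state lies at most $CL^3N^{-1/4}$ above $E_{2N}$. The gap and the positivity of both ground states now give (21).

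By (20), the errors (21) sum to at most $\epsilon/2$ over all grids beyond some $N_*$ that is polynomial in $L/(\epsilon\delta)$. On the working grid, both $\nu$ and $\log(NL/(\epsilon\Delta))$ are at most $C_\mu\log(L/\epsilon)$. Theorem 1 with accuracy $\epsilon/2$, followed by prolongation, gives (5). This proves Theorem 2.

We point out that our algorithm differs from multigrid DMRG in how it treats large scales. It uses a hierarchy of chain lengths and global filtering steps, and refines the grid only below the scale $1/N_*$. No coarse model has to lie in the same phase as the target. Our proof does not show that the local sweeps of Ref. [2] converge. The output is accurate in norm, and energies should be evaluated on the working grid, since prolongation raises the kinetic energy. The exponents are far from those one would use in practice, and we report no numerical tests.

Several questions remain open. We expect a polynomial bond dimension to suffice, whereas (4) is quasi-polynomial. The bound also grows with $\sqrt\kappa$, so it weakens near the edge of a Mott plateau and gives nothing on the null set where $\kappa$ diverges. Finally, the line representation relies on bosons with on-site repulsion, and doped fermionic ladders will need a different argument.

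---

[1] S. R. White, Phys. Rev. Lett. **69**, 2863 (1992); U. Schollwöck, Ann. Phys. **326**, 96 (2011).

[2] M. Dolfi, B. Bauer, M. Troyer, and Z. Ristivojevic, arXiv:1203.6363.

[3] M. Ganahl and G. Vidal, arXiv:1801.02219; B. Tuybens, J. De Nardis, J. Haegeman, and F. Verstraete, arXiv:2006.01801.

[4] A. Shankar, K. Van Acoleyen, and J. Haegeman, arXiv:2606.14873.

[5] M. Kaplan and A. Tilloy, arXiv:2606.23823.

[6] M. B. Hastings, J. Stat. Mech. P08024 (2007).

[7] D. Kim and T. Kuwahara, arXiv:2411.02157.

[8] Z. Landau, U. Vazirani, and T. Vidick, Nat. Phys. **11**, 566 (2015).

[9] I. Arad, Z. Landau, U. Vazirani, and T. Vidick, arXiv:1602.08828.

[10] F. Verstraete and J. I. Cirac, Phys. Rev. B **73**, 094423 (2006).

[11] M. B. Hastings, arXiv:1506.08883; M. Aizenman and S. Warzel, arXiv:2406.10194.

[12] C. Rayudu and J. Takahashi, arXiv:2607.10765; S. Bravyi, D. Gosset, Y. Liu, and B. Wong, arXiv:2607.14401; D. Wei, arXiv:2609.26802.

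[13] J. Ginibre, Commun. Math. Phys. **16**, 310 (1970).

[14] M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994); D. Ueltschi, J. Math. Phys. **54**, 083301 (2013).

[15] S. Sheffield, *Random Surfaces*, Astérisque **304** (2005); C. McQuillan, arXiv:1301.2880; D. van Engelenburg and M. Lis, Commun. Math. Phys. **399**, 85 (2023).

[16] O. A. McBryan and T. Spencer, Commun. Math. Phys. **53**, 299 (1977).

[17] A. D. Wyner, IEEE Trans. Inf. Theory **21**, 163 (1975).

[18] I. V. Oseledets, SIAM J. Sci. Comput. **33**, 2295 (2011).
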